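\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fk}{\mathfrak k}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\begin{document}

\title{Families of Cubic Fields with Prime Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $y^2+z^6$, $4z^6-27y^2$ and $27y^2-4z^6$ each take infinitely many prime values. It follows that there are infinitely many cubic fields of prime discriminant, and that the class number of $\Q(\zeta_p)^+$ is divisible by $3$ for infinitely many primes $p$.
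\end{abstract}

\maketitle

The simplest cubic fields of Shanks \cite{shanks} have explicit units, hence small regulators and large class numbers. Balady \cite{balady} placed them, with the families of Lecacheux, Washington and Kishi, in a single construction. A classical application of such families concerns the class number $h_p^+$ of $\Q(\zeta_p)^+$: when a real abelian field has prime conductor $p$, its class number divides $h_p^+$. Ankeny, Chowla and Hasse \cite{ACH} used quadratic fields in this way, and Seah, Washington and Williams \cite{SWW} used Shanks's fields. These families have one parameter, however, and no nonlinear polynomial in one variable is known to be prime infinitely often. As far as I know, it has remained open whether $h_p^+>1$ for infinitely many primes $p$. We settle this by trading the cyclic Galois group for a second parameter. The polynomial
\begin{equation}\label{family}
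P_{y,z}=x^3-z^2x+y
\end{equation}
has discriminant $4z^6-27y^2$, and we show that this is infinitely often prime. The same proof applies to $y^2+z^6$.

Friedlander and Iwaniec \cite{FI} found primes of the form $y^2+z^4$. They reached $y^2+z^6$ only by assuming that exceptional characters exist \cite{illusory}, a hypothesis since refuted \cite{openai}. Merikoski \cite{mercubic} treated $ay^2+bz^3$ under a conjecture on Hecke eigenvalues, and Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} treated $y^2+h$ for almost all $h$ in a short range. For cubic fields, Taniguchi and Thorne \cite{TT} obtained discriminants with at most three prime factors.

The first section states the main theorem and the bilinear estimate behind it. The next three prove that estimate, the fifth finds the primes, and the last deduces the results on class numbers.

\section{The Families}\label{families}

\begin{theorem}\label{main}
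Each of the polynomials $y^2+z^6$, $4z^6-27y^2$ and $27y^2-4z^6$ takes at least $X^{2/3-o(1)}$ distinct prime values in $[2,X]$ as $X\to\infty$.
\end{theorem}

Up to sign, these polynomials are the norms of $b+y\sqrt d$, where $b=cz^3$ and $(c,d)$ is $(1,-1)$ or $(2,27)$. We will choose $z$ at random from a special family. Put
\begin{gather*}
\LL=\log\log X,\qquad Q=e^{\sqrt\LL},\qquad m=\lceil\LL^2\rceil,\qquad E=e^{\LL^2},\qquad H=Q^m,\\
T_0=\exp((\log X)^{1/10}),\qquad T=\exp((\log X)^{1/5}).
\end{gather*}
A quantity is \emph{negligible} if it is $O_C((\log X)^{-C})$ for every $C$. We write $A\lesssim B$ for $|A|\le H^{o(1)}B$. Thus $E^{O(1)}$, $m^{O(m)}$ and $(\log X)^{O(\LL)}$ are all $\lesssim1$, and fixed negative powers of $H$ are negligible. We write $e(x)=e^{2\pi ix}$, and $\tau_2$ is the divisor function.

We use three kinds of disjoint sets of primes, called pools.
\begin{itemize}
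\item There are $3m$ \emph{low} pools in $(Q,2Q]$, of equal size $Q^{1-o(1)}$ divisible by $4$.
\item There are $m$ \emph{middle} pools in $(Q^2,2Q^2]$, of equal size $Q^{2-o(1)}$ divisible by $4$.
\item The $l$th \emph{high} pool is the set of primes in $(U_l,2U_l]$. Here $U_1=H^{1/2000}$, and $U_{l+1}$ is $U_l^2$ if $U_l\le X^{1/\LL}$ and $2U_l$ otherwise. We stop as soon as $\prod U_l\ge X^{1/6}$. There are $O(\LL)$ high pools, and $U_l\le X^{o(1)}$.
\end{itemize}
From each high pool select one prime. From each low or middle pool select half of the primes, and then delete one of these. All choices are uniform and independent. Let $z$ be the product of the resulting primes.

Then $z=X^{1/6+o(1)}$, and each value has probability at most $X^{-1/6+o(1)}$. Since $\log z$ lies in an interval of length $O(Q^3)$, there is $Y=X^{1/2+o(1)}$ such that $Y<b\le2Y$ with probability at least $1/\log X$. Fix a smooth $\Theta:\mathbb R\to[0,1]$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.

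\begin{theorem}\label{bilinear}
Fix $\tau>0$. Let $MN=Y$ and $X^\tau\le M/N\le X^{1/6-\tau}$. Let $\alpha,\beta$ be functions on $\Z^2$, bounded by $1$ and supported on primitive vectors of lengths $\asymp M$ and $\asymp N$ respectively. Assume that
\begin{equation}\label{SW}
\Bigl|\sum_{\nu\equiv\rho\ (r)}\beta(\nu)e(\xi\cdot\nu/N)\Bigr|\le N^2/T
\qquad(r\le T,\ \rho\in\Z^2,\ |\xi|\le T).
\end{equation}
Then
\[
\frac1Y\,\E_z\,\Theta(b/Y)\sum_{\det(\mu,\nu)=b}\alpha(\mu)\beta(\nu)
\]
is negligible.
\end{theorem}

Here is the idea. Put $R\asymp M/N$, so that a given $z$ is available to a given $\mu$ with probability about $1/R$. Following \cite{FI}, the Cauchy--Schwarz inequality leads to pairs $z_1,z_2$ and a congruence between their cubes. If $z_1/z_2$ has height $k$, the congruence has modulus about $k^3/R$, and there are $k^2$ ratios to try. So solutions can be counted when $k<R$. But the diagonal is harmless only when $k>R$, and the two conditions just fail to overlap.

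When $z$ has many small prime factors, it has far more than $k$ neighbors at height $k$. This is the phenomenon behind large GCD sums \cite{gal} and the resonance method \cite{sound}. These neighbors do not form a clique, so Cauchy--Schwarz cannot use them. We show instead that the graph induced on the available $z$ is almost positive semidefinite for most $\mu$. This step is in the spirit of \cite{HR} and uses the sampling method of Rudelson \cite{rudelson}.

We need the prime number theorem in the following form.

\begin{lemma}\label{PNT}
Fix $C$, and let $\psi$ be a Hecke character of $\Q$ or $\Q(\sqrt d)$ whose modulus and archimedean parameters are at most $T^C$. For $X^{1/\LL}\le x\le X^2$, the sum $\sum_{\Nm\fp\le x}\psi(\fp)\log\Nm\fp$ is $x^{1+it}/(1+it)+O(xT^{-C})$ if $\psi$ is induced by $\Nm^{it}$, and $O(xT^{-C})$ otherwise.
\end{lemma}
\begin{proof}
This follows from the classical zero-free region \cite[Chapter 5]{IK}, provided that no real character in the range has a real zero within $(\log X)^{-1/3}$ of $1$. Such a zero would be a zero of the zeta function of a field of degree at most $4$ and discriminant $T^{O(1)}$. By Stark \cite{stark}, it would come from a quadratic subfield. But real zeros $\sigma$ of quadratic Dirichlet $L$-functions of conductor $q$ satisfy $1-\sigma\gg1/\log q$ by \cite{openai}; see also \cite{kerr}.
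\end{proof}

The Landau--Page theorem alone excludes these zeros for an unbounded set of $X$. So the infinitude statements in this paper do not depend on \cite{openai}.

\section{The Graph}\label{graph}

Let $X^{\tau/2}\le R\le X^{1/6-\tau}$. Since $U_l\le U_1\prod_{i<l}U_i$, consecutive subproducts of the $U_l$ have ratio at most $U_1$. Hence there is a set $I$ of high pools for which
\begin{equation}\label{RU}
H^{5.001}\le R/U\le H^{5.002},\qquad U=\prod_{l\in I}U_l.
\end{equation}
It contains a pool with $U_l>X^{1/\LL}$. Let $u$ be the part of $z$ coming from $I$, and let $z'$ be the part coming from the other high pools.

Define a random pair $(z_1,z_2)$ of copies of $z$ as follows. They share $z'$ and the selected half of every low and middle pool. The primes in $u$ and the deleted primes are chosen independently for $z_1$ and $z_2$. Call a low pool, a middle pool or a pool in $I$ \emph{idle} if its two choices agree. Let $\mathcal A$ be the event that at most $m/20$ middle pools are idle. Its complement has probability $\lesssim H^{-1/10}$.

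Let $\phi(x)=\sum_{|h|\le R}(1-|h|/R)e(hx)$. This function is nonnegative, and is at least $R/3$ when $x$ is within $1/(2R)$ of an integer.

\begin{theorem}\label{positive}
There is a function $\mathcal E\ge0$ on $\mathbb R/\Z$ with $\int\mathcal E\lesssim H^{-1/400}$ such that, for every $x$ and every function $f$ with $|f(z)|\le\phi(cz^3x)$,
\[
|\E f(z)|^2\le\E\,\one_{\mathcal A}f(z_1)\overline{f(z_2)}+\mathcal E(x).
\]
\end{theorem}

\begin{proof}
By Cauchy--Schwarz we may fix $z'$ and the selected halves of the middle pools. Let $\Pi$ be the product of the primes in these halves. Then $z=z'ug\Pi/s$, where $g$ is the low part and $s$ is the product of the deleted middle primes. Replace $cz'^3x$ by $x$, which we take to be uniformly random.

Let $G$ be the set of values of $g$, so $|G|\le2^Q$. Norms and inner products of functions on $G$ refer to the uniform probability measure. Let $P$ be the Markov operator taking the low part of $z_1$ to that of $z_2$. It is positive semidefinite, because these two parts are conditionally independent and identically distributed. Put
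\[
F_s(g)=\E_uf(z'ug\Pi/s),\qquad w_s(g)=\E_u\phi\bigl((ug\Pi/s)^3x\bigr).
\]
Then $|F_s|\le w_s$, and the pair average in the theorem is $\E_{s,s'}\one_{\mathcal A}\ip{F_s}{PF_{s'}}$. All error terms below are bounded in terms of the $w_s$ alone, so they are uniform in $f$.

\emph{Second moments.} Each $w_s(g)$ has mean $1$. Suppose two values of $g\Pi/s$ have ratio $a/a'$ in lowest terms. The covariance of the corresponding values of $w$ is at most the average over $u,u'$ of the number of solutions of $h(ua)^3=h'(u'a')^3$ with $0<|h|,|h'|\le R$. If $u/u'=v/v'$ in lowest terms, this number is at most $2R\max(a,a')^{-3}\min(v,v')^{-3}$. Averaging one pool at a time gives $\E\min(v,v')^{-3}\lesssim1/U$. So the covariance is
\begin{equation}\label{cov}
\lesssim H^{5.002}\max(a,a')^{-3}.
\end{equation}
In two steps of $P$, a given low pool returns to its initial state with probability $Q^{-2+o(1)}$. Otherwise it contributes a factor at least $Q$ to both $a$ and $a'$. As there are $3m$ low pools,
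\begin{equation}\label{m1}
\E\|Pw_s-1\|^2\lesssim H^{5.002-6}\le H^{-0.99}.
\end{equation}

Next write $x=x_0+\sum_{p\mid\Pi}a_p/p^3$, with $x_0$ and the \emph{labels} $a_p\bmod p^3$ uniform and independent. The function $w_s$ depends only on $x_0$ and the labels of the primes dividing $s$. For a set $J$ of middle pools, let $w_s^J$ be its conditional expectation given $x_0$ and the labels in $J$. Averaging over $a_p$ keeps just the frequencies $h$ divisible by $p^3$. The count leading to \eqref{cov} therefore gives
\begin{equation}\label{m2}
\E\|w_s^J-1\|^2\lesssim H^{5.002}Q^{-6(m-|J|)}\le H^{-0.39}\qquad(|J|\le m/10).
\end{equation}

\emph{The large eigenvalues.} Put
\[
\epsilon=H^{-0.01},\qquad\delta=H^{-0.025},\qquad\lambda=H^{0.025}.
\]
Write $P=P_>+P_<$, where $P_>$ carries the eigenvalues exceeding $\epsilon$. Then $P_>=P\Xi P$ with $\|\Xi\|\le1/\epsilon$. Since $P_>$ is positive semidefinite and fixes the constants,
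\[
\E_{s,s'}\ip{F_s}{P_>F_{s'}}\ge|\E_s\ip{F_s}1|^2.
\]
Each term is at most $\epsilon^{-1}\|Pw_s\|\|Pw_{s'}\|$ in absolute value. By \eqref{m1}, inserting $\one_{\mathcal A}$ makes an error of mean $\lesssim H^{-0.09}$. It remains to bound the contribution of $P_<$.

\emph{Decoupling.} Condition on the set $J_0$ of idle middle pools, where $|J_0|\le m/20$, and on the primes deleted from them. In every other middle pool, split the selected primes at random into two equal parts. Let $A$ be the set of $s$ which use the first parts, and $B$ the set which use the second parts. Choosing $(s,s')$ uniformly from $A\times B$ reproduces the conditional law of the pair. A subscript $A$ or $B$ will denote the average over that set. We must bound $\ip{F_A}{P_<F_B}$.

Given $x_0$ and the labels in $J_0$, the families $(w_s)_{s\in A}$ and $(w_s)_{s\in B}$ are independent. By \eqref{cov}, the mean of $\ip{w_B}{Pw_B}$ over $x$ is $\lesssim H^{5.002}H^{-3}Q^{-2(m-|J_0|)}$. A given $J_0$ has probability $\lesssim Q^{-2|J_0|}$. Averaging over $J_0$ as well, we get
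\begin{equation}\label{m3}
\E\ip{w_B}{Pw_B}\lesssim H^{0.002}.
\end{equation}

\emph{Pruning.} Suppose $0\le v\le w_A$ and $\E\ip v1\lesssim1/\lambda$. If $|F|\le v$ and $|F'|\le w_B$, then
\begin{gather*}
|\ip F{P_<F'}|\le\ip v1+\ip{w_A}{|Pw_B-1|}+\epsilon^{-1}\|Pv\|\|Pw_B\|,\\
\|Pv\|^2\le\ip{Pv}{Pw_A}\le\ip v1+\|Pw_A\|\|Pw_A-1\|.
\end{gather*}
By independence, $w_A$ may be replaced by $w_A^{J_0}$ when we take the mean of $\ip{w_A}{|Pw_B-1|}$. Thus \eqref{m1} and \eqref{m2} bound the mean of the first right-hand side by $\lesssim\epsilon^{-1}\lambda^{-1/2}=H^{-1/400}$. So we may remove mean mass $\lesssim1/\lambda$ from $w_A$, and likewise from $w_B$.

We do this twice. First let $w_s^\flat$ equal $w_s$ at the points where $w_s^J\le2$ for all $|J|\le m/10$, and $0$ elsewhere. Since $t\le2(t-1)^2$ for $t\ge2$, the mean mass removed is $\lesssim H^{-0.39}$ by \eqref{m2}. For these $J$, the conditional expectation of $w_s^\flat$ given $x_0$ and the labels in $J$ is at most $2$.

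Second, put $\mathcal K=P(1+w_B^\flat)P$, where functions act by multiplication. For $s\in A$, let $\tilde w_s$ equal $w_s^\flat$ where $\mathcal Kw_s^\flat\le\lambda$, and $0$ elsewhere. By independence, the mean mass removed is at most
\[
\lambda^{-1}\E\ip{1+w_B^\flat}{(Pw_s^\flat)^2}\le3\lambda^{-1}\E\|Pw_s\|^2\lesssim1/\lambda.
\]
The matrix $\mathcal K$ has nonnegative entries, so Schur's test gives $\|\tilde w_s^{1/2}\mathcal K\tilde w_s^{1/2}\|\le\lambda$.

\emph{Sampling.} Fix $x_0$, the labels in $J_0$, and the labels used by $B$. Define
\[
L(h_1,h_2)=P\bigl((w_B^\flat)^{1/2}h_1+h_2\bigr),\qquad L_1=L(L^*L+\delta)^{-1/2},\qquad Z_s=L_1^*\tilde w_sL_1.
\]
Then $LL^*=\mathcal K$, $\|L_1\|\le1$ and $\|Z_s\|\le\lambda/\delta=H^{0.05}$. For $s\in A$, the positive semidefinite matrix $Z_s$ depends only on the labels of $s$. Its conditional expectation given at most $m/20$ further labels has norm at most $2$.

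We use the matrix Rosenthal inequality \cite[Theorem A.1]{CGT}. For independent positive semidefinite matrices $Z_1,\dots,Z_n$ of dimension at most $2^{Q+1}$, it gives
\[
\Bigl(\E\Bigl\|\frac1n\sum Z_i\Bigr\|^Q\Bigr)^{1/Q}\le\frac2n\sum\|\E Z_i\|+\frac{CQ}n\Bigl(\sum\E\|Z_i\|^Q\Bigr)^{1/Q}.
\]
Apply this to each middle pool outside $J_0$ in turn, conditionally on the other pools. Here $n=Q^{2-o(1)}$, so $n^{1/Q}\ll1$. For $\Gamma=\|Z_A\|$ we obtain
\[
(\E\Gamma^Q)^{1/Q}\le C^m\sum_J(Q/n)^{|J|}\max_s\bigl\|\E[Z_s\mid\text{labels in }J]\bigr\|_\infty\lesssim1.
\]
Indeed, the last norm is at most $2$ if $|J|\le m/20$, and otherwise $(Q/n)^{|J|}\lesssim H^{-0.05}$. By the definition of $\Gamma$, every $h=(h_1,h_2)$ satisfies
\[
\ip{\tilde w_A}{|Lh|^2}\le\Gamma\bigl(\|Lh\|^2+\delta\|h\|^2\bigr).
\]

Now let $|F|\le\tilde w_A$ and $|F'|\le w_B^\flat$. Then $P_<F'=Lh$ for $h=(F'(w_B^\flat)^{-1/2},-\Xi PF')$. Also $\|P_<F'\|^2\le\epsilon\ip{F'}{PF'}\le\epsilon\ip{w_B}{Pw_B}$. Hence
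\[
|\ip F{P_<F'}|^2\le\ip{w_A}1\,\Gamma\,\bigl(\epsilon\ip{w_B}{Pw_B}+\delta\ip{w_B}1+\delta\epsilon^{-2}\|Pw_B\|^2\bigr).
\]
By \eqref{m1} and \eqref{m3}, the last factor has mean $\lesssim H^{-0.005}$. The first two factors have second moments $\lesssim1$. So the square root of the right side has mean $\lesssim H^{-1/400}$, as required.
\end{proof}

\section{The Characters}\label{characters}

Let $\nu,\nu'\in\Z^2$ be primitive and independent. There is a unique unit $t$ modulo $\det(\nu,\nu')$ with $\nu'\equiv t\nu$. The determinant and $t$ together determine the $\mathrm{SL}_2(\Z)$-orbit of the pair. Call $\Lambda\subset\Z^2$ a \emph{$q$-lattice} if $\Z^2/\Lambda$ is cyclic of order $q$. A primitive $\nu$ lies in exactly one of these, namely $\Z\nu+q\Z^2$. Two primitive vectors lie in the same one exactly when $q$ divides their determinant. We use two elementary counts.
\begin{enumerate}
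\item[(a)] An orbit of pairs with $|\det|\ge MN/K$, where $K\ge1$, has $O(K^4)$ members of lengths $\ll M$ and $\ll N$. Indeed, a matrix relating two such members has entries $O(K)$.
\item[(b)] If $\nu$ is primitive and $|\nu|\asymp N$, then $O(1)$ vectors $\nu'$ of length $\ll N$ give any one value of $\det(\nu,\nu')$. So for $q\le N^2$, the $q$-lattice of $\nu$ has $O(N^2/q)$ vectors of length $\ll N$.
\end{enumerate}
We also use the large sieve in the form familiar from the Barban--Davenport--Halberstam theorem \cite[Chapter 17]{IK}:
\begin{equation}\label{LS}
\sum_{n\le n_0}\frac1{\varphi(n)}\sum_{\substack{\psi\bmod n\\\operatorname{cond}\psi>n_2}}\Bigl|\sum_{k\le n_1}c_k\psi(k)\Bigr|^2\ll\Bigl(n_0+\frac{n_1}{n_2}\Bigr)(\log 2n_0)^2\sum|c_k|^2.
\end{equation}
Its use for bilinear forms of this kind follows \cite{mersparse}. It says nothing about the cubic characters, which need their own argument. Put $D=H^{200}$.

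\begin{lemma}\label{cubic}
Suppose $X^\tau\le V^2=N^2/q\le X$. For primitive $\nu,\nu'$ with $\det(\nu,\nu')=q\Delta$ and $\Delta$ a nonzero integer, put
\[
\kappa(\nu,\nu')=\sum_{\delta}\theta(\Delta,\delta)\leg t\delta_3,\qquad|\theta|\le1.
\]
Here $\delta\in\Z[\zeta_3]$ satisfies $\delta\equiv1\pmod3$, $|\delta|^2\mid\Delta$ and $|\delta|^2>D$. Put $\kappa=0$ for other pairs. If $\beta_1,\beta_2$ are bounded and supported on primitive vectors of length $\asymp N$, then
\[
\mathcal B=\sum_{\nu,\nu'}\beta_1(\nu)\beta_2(\nu')\kappa(\nu,\nu')\lesssim N^2V^2H^{-1/200}.
\]
\end{lemma}

\begin{proof}
Write $[\ ,\ ]=\det/q$. The definition of $\kappa$ extends to any two primitive vectors of a $q$-lattice $\Lambda$, with $\nu'\equiv t\nu\pmod{\Delta\Lambda}$. Let $\ell$ be a random prime in $(H,2H]$ with $\ell\equiv2\pmod3$. Apply Cauchy--Schwarz in $\nu$, and then over the $\ell+1$ lines of $\Lambda/\ell\Lambda$ which can contain $\nu'$. This gives
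\[
|\mathcal B|^2\ll N^2H\,\E_\ell\sum_{\ell q\mid\det(\nu_1,\nu_2)}\Bigl|\sum_\nu\gamma(\nu/N)\kappa(\nu,\nu_1)\overline{\kappa(\nu,\nu_2)}\Bigr|.
\]
Here $\nu_1,\nu_2$ lie in the support of $\beta_2$, the vector $\nu$ is primitive in their $q$-lattice, and $\gamma$ is a fixed smooth cutoff. Put $n=[\nu_1,\nu_2]=\ell n'$, $a_i=[\nu,\nu_i]$ and $K=H^{1/100}$. We have $|\kappa(\nu,\nu_i)|\le\tau_2(a_i)^2$. By (b) and Cauchy--Schwarz, the terms with $|n|<V^2/K$ or $\ell\mid n'a_1a_2$ contribute $\lesssim N^4V^4/K$. We discard them.

Let $\nu_2\equiv\lambda\nu_1\pmod{n\Lambda}$, and let $\lambda'=\lambda\bmod n'$. By (a), each $(n,\lambda)$ arises from $O(qK^4)$ pairs. We have $n\nu=a_2\nu_1-a_1\nu_2$, and $\nu\mapsto(a_1,a_2)$ maps $\Lambda$ onto the solutions of $a_2\equiv\lambda a_1\pmod n$. Moreover $\nu\equiv x\nu_1\pmod{a_1\Lambda}$ with $x=(a_2-\lambda a_1)/n$, and
\[
\ell x\equiv(a_2-\lambda'a_1)/n'\pmod{a_1}.
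\]
The value of $t$ for $(\nu,\nu_1)$ is $x^{-1}$. It is therefore $\ell$ times a residue which depends only on $n',\lambda',a_1,a_2$. The same holds for $(\nu,\nu_2)$. The primitivity of $\nu$ says that $(\ell x,a_1)=1$, and so it too depends only on these data.

As a function of $(a_1,a_2)/V^2$, the cutoff $\gamma(\nu/N)$ has bounded support and Fourier transform $O((1+|\xi|/K)^{-3})$. Fourier inversion removes it at a cost $O(K^2)$. What remains of $|\mathcal B|^2$ is thus at most $O(N^2HqK^6)$ times a sum of the form
\[
\Sigma=\sum_{(n',\lambda',a_1,a_2,\delta_1,\delta_2)}C\ \E_\ell\ \varepsilon\,\leg\ell{\delta_1}_3\overline{\leg\ell{\delta_2}}_3.
\]
The tuples satisfy $0<|n'|\ll V^2/H$, $0<|a_i|\ll V^2$, $(\lambda',n')=1$ and $a_2\equiv\lambda'a_1\pmod{n'}$, and $\delta_i$ is admissible for $a_i$. There are $\lesssim V^6/H$ of them. The bounded coefficient $C$ depends on the tuple but not on $\ell$. The bounded coefficient $\varepsilon$ depends only on $\ell,n',\lambda'$ and $a_2/a_1\bmod\ell$, and vanishes if $\ell\mid n'a_1a_2$. It suffices to prove $\Sigma\lesssim V^6H^{-3/2}$.

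Apply Cauchy--Schwarz over the tuples. The terms $\ell=\ell'$ are acceptable. For $\ell\ne\ell'$, we need
\begin{equation}\label{offdiag}
\sum_{n\ll V^2H}\ \sum_{\lambda\in(\Z/n)^\times}\Bigl|\sum_{a_2\equiv\lambda a_1\ (n)}f(a_1)\overline{f(a_2)}\Bigr|\lesssim V^6H^{-2}.
\end{equation}
Here $f(a)=\sum_\delta(\ell\ell'^2/\delta)_3$, summed over the $\delta$ admissible for $a$, when $(a,\ell\ell')=1$ and $0<|a|\ll V^2$; otherwise $f(a)=0$.

We first claim that, for any modulus $r$,
\begin{equation}\label{prog}
\sum_{a>0,\ a\equiv\rho\ (r)}f(a)\ll V^2rH^2D^{-1/2}.
\end{equation}
Write $a=a'|\delta|^2$ and fix $a'\ll V^2/D$. By cubic reciprocity the symbol is $(\delta/\ell)_3(\delta/\ell')_3^2$. The summand, including the congruence conditions, is periodic in $\delta$ modulo $3r\ell\ell'$. It has mean zero. Indeed, $(\cdot/\ell)_3$ is nontrivial on the elements of norm one modulo any power of $\ell$, since $3\nmid\ell-1$, and multiplying $\delta$ by such an element at $\ell$ preserves the congruences. The sum over $\delta$ is therefore $O(rH^2V/\sqrt{a'})$. Summing over $a'$ proves \eqref{prog}.

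In \eqref{offdiag}, put $g=(a_1,n)=(a_2,n)$. A pair $(a_1,a_2)$ occurs for at most $g$ values of $\lambda$, so the terms with $g>H^4$ contribute $\lesssim V^6H^{-3}$. For $g\le H^4$, put $S(\psi)=\sum_af(ga)\psi(a)$. By Cauchy--Schwarz and orthogonality, these terms contribute
\[
\ll\sum_{g\le H^4}gV^2H\Bigl(\sum_{n\ll V^2H}\frac1{\varphi(n)}\sum_{\psi\bmod n}|S(\psi)|^4\Bigr)^{1/2}.
\]
We need the expression in parentheses to be $\lesssim V^8H^{-22}$. For conductors exceeding $H^{22}$, this is \eqref{LS} applied to $S(\psi)^2$. There are at most $H^{44}$ other characters for each $n$. For these, pass to the primitive character by inclusion and exclusion over $j\mid n$. Estimate trivially if $j>H^{17}$. Otherwise use \eqref{prog} on at most $H^{22}$ progressions of modulus at most $H^{43}$. This gives $S(\psi)\lesssim\tau_2(n)^3V^2H^{-17}$, which suffices.
\end{proof}

The next lemma handles characters of small conductor. Call a high pool \emph{big} if $U_l>T_0$.

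\begin{lemma}\label{peel}
Let $\beta$ be as in Theorem \ref{bilinear} and $|\xi|\le T$. Let $r\le T_0^{O(1)}$ be prime to the big pools. Let $q$ be the cube of the product of independent random primes, one from each of a given set of big pools, and suppose that always $q\le N^2X^{-\tau}$. Put
\[
\mathcal V(q)=\frac{qr^2}{N^4}\sum_{q\text{-lattices }\Lambda}\ \sum_{\rho\bmod r}\Bigl|\sum_{\nu\in\Lambda,\ \nu\equiv\rho\ (r)}\beta(\nu)e(\xi\cdot\nu/N)\Bigr|^2.
\]
Then $\E\,\mathcal V(q)\ll T_0^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{SW}, $\mathcal V(1)\le r^4T^{-2}$. So it is enough to show that
\[
\E_p\mathcal V(q'p^3)\le\mathcal V(q')+O(T_0^{-2/3})
\]
when $p$ runs through one big pool $(U_l,2U_l]$. Fix a $q'$-lattice $\Lambda'$ and a class $\rho$, and let $S_\Lambda$ be the inner sum. The vectors concerned lie in a coset of $r\Lambda'$. Let $\widehat S$ be their exponential sum in coordinates given by a reduced basis of $r\Lambda'$. Each $\Lambda\subset\Lambda'$ meets at most $p^3$ classes modulo $p^3$, and a primitive class belongs to only one $\Lambda$. Hence
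\[
p^3\sum_{\Lambda\subset\Lambda'}|S_\Lambda|^2\le\sum_{\eta\in(\Z/p^3)^2}|\widehat S(\eta/p^3)|^2.
\]
The terms $\eta=0$ add up to at most $\mathcal V(q')$. As $p$ varies, the nonzero points $\eta/p^3$ are $(2U_l)^{-6}$-spaced. Suppose the second minimum of $\Lambda'$ is at most $N/(rU_l^6)$. Then the coordinates lie in a box of area $O(N^2/(q'r^2))$ with both sides $\gg U_l^6$. The two-dimensional large sieve \cite{huxley} bounds the sum over $p$ and $\eta\ne0$ by $O(N^2/(q'r^2))\sum|\beta(\nu)|^2$. These lattices contribute in total $O(1)$ divided by the size of the pool.

Every other $\Lambda'$ has a nonzero vector of length at most $\varrho\ll q'rU_l^6/N$. A vector which is $j$ times a primitive one lies in $O(j)$ of the $q'$-lattices. So there are $O(\varrho^2\log X)$ such lattices. By (b) they contribute $O(r^2\varrho^2\log X/q')\le X^{-\tau+o(1)}$.
\end{proof}

\section{The Bilinear Form}

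We now prove Theorem \ref{bilinear}. Take $R=M/(C_0N)$ in Section \ref{graph}, with $C_0$ a large constant, and put
\[
f_\mu(z)=\Theta(b/Y)\sum_{\det(\mu,\nu)=b}\beta(\nu).
\]
For primitive $\mu$ of length $\asymp M$, this sum has at most one nonzero term. Choose $\mu^*$ with $\det(\mu,\mu^*)=1$, and let $x(\mu)=\mu\cdot\mu^*/|\mu|^2\bmod1$. If $\det(\mu,\nu)=b$, then $bx(\mu)\equiv\mu\cdot\nu/|\mu|^2\pmod1$. So $|f_\mu(z)|\le3R^{-1}\phi(bx)$ for all $x$ within $M^{-2}$ of $x(\mu)$. The points $x(\mu)+i|\mu|^{-2}$ lie in the $\mathrm{SL}_2(\Z)$-orbit of $i$. Hence an interval of length $M^{-2}$ contains $x(\mu)$ for $O(1)$ of our $\mu$.

Let $\Phi\ge0$ be smooth and supported in an annulus, with $\Phi(\mu/M)\ge|\alpha(\mu)|$. Apply Cauchy--Schwarz in $\mu$, and then Theorem \ref{positive} averaged over $x$ near $x(\mu)$. We get
\[
\Bigl|\sum_\mu\alpha(\mu)\E f_\mu(z)\Bigr|^2\ll M^2\bigl(|\mathcal S|+N^2H^{-1/400+o(1)}\bigr),
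\]
where
\[
\mathcal S=\E\,\one_{\mathcal A}\sum_{\mu\text{ primitive}}\Phi(\mu/M)f_\mu(z_1)\overline{f_\mu(z_2)}.
\]
It remains to show that $\mathcal S/N^2$ is negligible.

\subsection*{The congruence}
Write $b_i=cz_i^3=qk_i^3$, where $q=c\gcd(z_1,z_2)^3$. On $\mathcal A$ we have $k_1\ne k_2$. If $\det(\mu,\nu_i)=b_i$, then
\[
\det(\nu_1,\nu_2)\mu=b_2\nu_1-b_1\nu_2.
\]
The three vectors are primitive, so $\det(\nu_1,\nu_2)=q\Delta$ for a nonzero integer $\Delta\ll N^2/q$. Conversely, such a pair determines $\mu=(k_2^3\nu_1-k_1^3\nu_2)/\Delta$. For $j\mid q$, we have $\mu\in j\Z^2$ exactly when
\begin{equation}\label{cong}
k_2^3\equiv tk_1^3\pmod n,\qquad n=j|\Delta|.
\end{equation}
If $\mu$ is integral, its content divides $q$. So we detect primitivity by inclusion and exclusion over squarefree $j\mid q$.

Given $z_1,z_2,\Delta,j$, there are at most $q/j$ values of $t\bmod q\Delta$ satisfying \eqref{cong}. Each determines an orbit of triples $(\mu,\nu_1,\nu_2)$. By (a), applied to $(\mu,\nu_1)$, each orbit contributes $O(1)$. So $\Delta$ and $j$ contribute $O(q/j)$. This justifies three truncations.
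\begin{itemize}
\item We discard the pairs $(z_1,z_2)$ for which a pool in $I$ is idle. They have negligible probability.
\item We discard $j>E$. Since $\sum_{p\mid q}p^{-1+1/\log Q}\ll1$, Rankin's trick gives $\sum_{j>E}1/j\ll E^{-1/\log Q}$, which is negligible.
\item We smoothly remove the terms with $q|\Delta|\le N^2/E$.
\end{itemize}
The congruence \eqref{cong} forces $(k_1k_2,n)=1$, so it can be detected by characters. For each $j\le E$ we are left with the average over the pair $(z_1,z_2)$ of
\begin{equation}\label{expanded}
\frac q{jN^2}\sum_{\nu_1,\nu_2}\beta(\nu_1)\overline{\beta(\nu_2)}\,\Psi\Bigl(\frac{b_1}Y,\frac{b_2}Y,\frac{\nu_1}N,\frac{\nu_2}N\Bigr)\frac n{\varphi(n)}\sum_{\chi\bmod n}\bar\chi(t)\chi^3(k_2)\bar\chi^3(k_1).
\end{equation}
The smooth function $\Psi$ collects the cutoffs, the weight $\Phi(\mu/M)$ and the factor $N^2/(q|\Delta|)$. It has fixed compact support, vanishes when $q|\Delta|\le N^2/E$, and has derivatives of any fixed order bounded by $E^{O(1)}$. Its Mellin or Fourier transform in any of the variables is $\ll E^{O(1)}(1+|\xi|)^{-10}$. Separating variables therefore costs a factor $\lesssim1$, and frequencies exceeding $T$ may be ignored. It suffices to bound the average of \eqref{expanded} by $N^2$ times a fixed negative power of $H$.

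\subsection*{Characters with $\chi^3$ nonprincipal}
Condition on $q$, which determines the idle pools. We may assume that $b_1\asymp Y$ is possible. Each low or middle pool that is not idle, and each pool in $I$, supplies one prime to $k_1$ and another to $k_2$. These two primes form a uniformly random ordered pair of distinct primes from a set comprising at least half of the pool, and the pools are independent.

Let $k_*$ be the largest possible value of $k_i$. By \eqref{RU},
\[
k_*\lesssim UH^5\le RH^{-0.001},\qquad n\le n_0:=O(EN^2/q)\lesssim k_*^3/R.
\]
Apply Mellin inversion in $b_1,b_2$. The average over $k_1,k_2$ becomes $A(\chi^3)$, where
\[
A(\psi)=\E\,k_1^{i\xi_1}k_2^{i\xi_2}\bar\psi(k_1)\psi(k_2).
\]
By (a), there are $\lesssim q$ pairs $(\nu_1,\nu_2)$ for each $\Delta$ and each $t\bmod n$. At most $3^{\omega(n)+1}$ characters $\chi$ have a given cube. Using Cauchy--Schwarz in $t$ and then in $n$, we bound the contribution by
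\begin{equation}\label{variance}
\lesssim q\sum_{n\le n_0}\Bigl(\sum_{\chi^3\ne\chi_0}|A(\chi^3)|^2\Bigr)^{1/2}
\lesssim N^2\Bigl(\sum_{n\le n_0}\frac1{\varphi(n)}\sum_{\psi\ne\chi_0}|A(\psi)|^2\Bigr)^{1/2}.
\end{equation}

The sum $A(\psi)$ factors over the pools, one of which exceeds $X^{1/\LL}$. So if $\psi$ has conductor at most $H$, Lemma \ref{PNT} gives $A(\psi)\ll1/T$.

For the other $\psi$, split each of the above sets of primes at random into two nearly equal parts, one for $k_1$ and one for $k_2$. This writes $A$ as an average of products $A_1A_2$, where $A_i$ is a character sum of length $k_*$ with coefficients $\lesssim1/k_*$. Apply \eqref{LS} to $A_1^2$ and $A_2^2$, whose coefficients are $\lesssim k_*^{-2}$. The expression in the last parentheses of \eqref{variance} is then
\[
\lesssim\frac{n_0+k_*^2/H}{k_*^2}\lesssim H^{-0.001}.
\]

\subsection*{Characters with $\chi^3$ principal}
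Now fix $k_1,k_2$ and apply Fourier inversion in $\nu_1,\nu_2$, using the uniform majorant for the transform of $\Psi$. We are left with sums
\begin{equation}\label{principal}
\frac q{N^2}\sum_{q\mid\det(\nu_1,\nu_2)}\beta_1(\nu_1)\overline{\beta_2(\nu_2)}\,\frac n{\varphi(n)}\one_{(n,k_1k_2)=1}\sum_\chi\chi(t).
\end{equation}
Here $\beta_i(\nu)=\beta(\nu)e(\xi_i\cdot\nu/N)$, and $\chi$ runs over the primitive characters with $\chi^3$ principal and conductor dividing $n$. Note that $N^2/q=R^2X^{o(1)}\ge X^\tau$.

Each $\chi$ is the product of a character modulo $9$ and a symbol $(\cdot/\delta)_3$ of conductor $|\delta|^2$ prime to $3$. For the terms with $|\delta|^2>D$, fix $\nu_1,\nu_2$ modulo $9$ and apply Lemma \ref{cubic} with $q/j$ in place of $q$. These terms are $\lesssim N^2H^{-1/200}$.

There are $O(D^2)$ other characters, and we treat them one at a time. In
\[
\frac n{\varphi(n)}=\sum_{h\mid n,\ h\text{ squarefree}}\frac1{\varphi(h)}
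\]
keep only $h\le T_0$. Also omit the primes of the big pools from the condition $(n,k_1k_2)=1$. By (b), these changes cost $\lesssim N^2/T_0$.

Write $q=q_0q_1$, where $q_1$ comes from the big pools outside $I$. It is independent of $q_0,k_1,k_2$, which we hold fixed, and $q_0\le T_0^{O(1)}$. Given $h$, the kernel in \eqref{principal} is now $\one_{q\mid\det}$ times a bounded function of $\nu_1,\nu_2$ modulo some $r\le T_0^{O(1)}$. We may take $r$ to be a multiple of $q_0$, prime to the big pools and independent of $q_1$. (Adding the terms with $\Delta=0$ costs only $O(q)$.)

A $q_0$-lattice contains $r^2/q_0$ classes modulo $r$, and each primitive class lies in just one $q_0$-lattice. By Cauchy--Schwarz over these classes, the sum is $\ll N^2(\mathcal V_1(q_1)+\mathcal V_2(q_1))$, where $\mathcal V_i$ is the quantity in Lemma \ref{peel} for $\xi_i$. Its mean is $O(N^2T_0^{-1/2})$. Since $T_0$ exceeds every fixed power of $H$, this completes the proof of Theorem \ref{bilinear}.

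\section{The Primes}

Let $\OO=\Z[\sqrt d]$. Its ideals prime to $2d$ factor uniquely and are principal. For $d=27$ this holds because $\Z[\sqrt3]$ has class number one and $2+\sqrt3$ generates $(\Z[\sqrt3]/3)^\times/\{\pm1\}$. Put $W=\exp((\log X)^{2/3})$, and call an ideal \emph{rough} if its norm has no prime factor $p\le W$.

Fix a nonzero smooth $\Theta_1\ge0$. Take it supported in $[1/40,1/20]$ for the first two polynomials of Theorem \ref{main}, and in $[1,2]$ for the third. For rough $\fn$ put
\[
a(\fn)=\E_z\,\Theta(b/Y)\sum_{(b+y\sqrt d)=\fn}\Theta_1(y/Y),\qquad A=\sum_\fn a(\fn),
\]
and put $a(\fn)=0$ otherwise. On the support, $b^2-dy^2$ has the required sign and size $\asymp Y^2$. As a polynomial in $y$ it has no fixed prime divisor, so the fundamental lemma of the sieve \cite[Chapter 6]{opera} gives $A\gg Y(\log X)^{-3}$.

For comparison, let $a'$ be constant on the rough ideals with $Y^2<\Nm\fn\le2Y^2$ and zero elsewhere, with total mass $A$. Put
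\[
\mathcal M=\sum_\fp a'(\fp)\asymp A\log W/\log X.
\]

Call an ideal imprimitive if a rational prime divides it. If it lies in the support of $a$, that prime exceeds $W$ and divides both $b$ and $y$. So these ideals have $a$-mass $O(\LL Y/W)$. Rough ideals of norm $O(Y^2)$ have $W^{o(1)}$ divisors. We may therefore ignore imprimitive ideals below.

\begin{lemma}\label{typeI}
Fix $\epsilon>0$. For both $a$ and $a'$, the following quantity is negligible:
\[
\frac1A\sum_{\fd\text{ rough},\ \Nm\fd\le X^{2/3-\epsilon}}\Bigl|\sum_{\fd\mid\fn}a(\fn)-\frac A{\Nm\fd}\Bigr|.
\]
\end{lemma}

\begin{proof}
For $a'$ this is the fundamental lemma. For $a$ we follow \cite{FI}. If $\fd$ is primitive of norm $n$, it divides $b+y\sqrt d$ exactly when $y\equiv\rho b\pmod n$, for a root $\rho=\rho(\fd)$ of $d\rho^2\equiv1\pmod n$. Replace the condition of roughness by upper and lower sieve weights of level $X^\eta$, with $\eta$ small. Their main terms agree up to a negligible factor.

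For each sieve modulus $j\le X^\eta$, which is prime to $n$, fix $y,b,n$ modulo $j$ and apply Poisson summation to $y$. The zero frequencies give the main term. For $n\asymp n_0$ the others contribute
\[
\frac Y{nj}\sum_{0<|h|\le n_0X^{2\eta}/Y}\widehat\Theta_1\Bigl(\frac{hY}{nj}\Bigr)\,\E_z\,c_{h,z}\,e\Bigl(\frac{hb\rho\bar j}n\Bigr),
\]
with bounded $c_{h,z}$. A change of variable in the integral defining $\widehat\Theta_1$ separates $h$ from $n$.

The large sieve for roots of quadratic congruences \cite{BBDT} states that
\[
\sum_{n\asymp n_0}\sum_\rho\Bigl|\sum_{k\le K}c_ke(k\rho/n)\Bigr|^2\ll(n_0+K)\sum|c_k|^2.
\]
Equivalently, an interval of length $1/n_0$ contains $O(1)$ points $\rho/n$. It therefore contains $O(j)$ points $\rho\bar j/n$, and the inequality holds for these with a loss $O(j)$. Apply it with $k=|h|b$. Then $K\ll n_0X^{2\eta}$ and $\sum|c_k|^2\ll X^{O(\eta)}n_0Y^{-1}X^{-1/6}$. The total error is
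\[
\ll X^{O(\eta)}Y(n_0/X^{2/3})^{1/2}\le YX^{O(\eta)-\epsilon/2}.\qedhere
\]
\end{proof}

Write $\vartheta(\fn)=\log\Nm\fn/\log X$. Fix a small $\tau>0$. By Lemma \ref{typeI} and the upper bound sieve, the ideals all of whose prime factors have $\vartheta\ge\tau/3$ have mass $O_\tau(\mathcal M)$ under both $a$ and $a'$.

\begin{lemma}\label{typeII}
Let $F$ be a fixed continuous function with compact support in the set of points of $(\tau/2,2)^k$ which have a subsum of coordinates in $(1/3,1/2)$. Then
\[
\sum_{\fp_1,\dots,\fp_k}(a-a')(\fp_1\cdots\fp_k)F(\vartheta(\fp_1),\dots,\vartheta(\fp_k))=o(\mathcal M).
\]
\end{lemma}

\begin{proof}
By the mass bound, we may approximate $F$ uniformly and assume that it is a product of smooth functions $F_i$ of one variable with short supports. Group the primes of the subsum into $\fk$ and the others into $\fm$. The sum becomes $\sum\alpha_0(\fm)\beta_0(\fk)(a-a')(\fm\fk)$, with bounded $\alpha_0,\beta_0$.

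Let $\varrho$ be the convolution of the functions $F_i(v)/v$ belonging to $\fk$. It is smooth and supported in $(1/3,1/2)$. Let $V_0\asymp1/\log W$ be the density of the rough ideals, and put
\[
\beta_1(\fk)=\one_{\fk\text{ rough}}\,\frac{\varrho(\vartheta(\fk))}{V_0\log X}.
\]
For every fixed $C$ and every character $\psi$ as in Lemma \ref{PNT},
\begin{equation}\label{hecke}
\sum_{\Nm\fk\le x}(\beta_0-\beta_1)(\fk)\psi(\fk)\ll xT^{-C}.
\end{equation}
To see this, evaluate the $\beta_0$ part by Lemma \ref{PNT}, one prime at a time. Evaluate the $\beta_1$ part by the fundamental lemma and the convexity bound for Hecke character sums. There are main terms only when $\psi$ is induced by $\Nm^{it}$, and then both equal $\int^x\varrho(\log v/\log X)v^{it}\,dv/\log X$.

By \eqref{hecke}, we may replace $\beta_0$ by $\beta_1$ in the sum against $a'$. To do the same for $a$, choose a smooth compactly supported $\Theta_2$ on $(\OO\otimes\mathbb R)^\times$ with $\sum_{N=2^i}\sum_{\varepsilon\in\OO^\times}\Theta_2(\varepsilon\nu/N)=1$. For each $N$, put $\beta(\nu)=(\beta_0-\beta_1)((\nu))\Theta_2(\nu/N)$, and write $b+y\sqrt d=\mu\nu$. Then $|\mu|\asymp M=Y/N$, and $M/N$ lies in the range of Theorem \ref{bilinear} for some fixed positive exponent. In coordinates $\mu=\mu_1+\mu_2\sqrt d$ and $\nu=\nu_1+\nu_2\sqrt d$,
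\[
b=\det\bigl((d\mu_2,-\mu_1),(\nu_1,\nu_2)\bigr).
\]
Both vectors are primitive when $\mu\nu$ is primitive and rough.

The factor $\Theta_1(y/Y)$ is a fixed smooth function of $\mu/M$ and $\nu/N$, so Fourier inversion separates it. To verify \eqref{SW}, expand the congruence and the smooth weight in characters of $(\OO/r)^\times\times(\OO\otimes\mathbb R)^\times$. This costs $T^{O(1)}$. Summing over units leaves only Hecke characters, to which \eqref{hecke} applies. Deleting the $O(N^2/W)$ imprimitive rough $\nu$ does no harm. Theorem \ref{bilinear} now allows the replacement.

Finally, in the sum with $\beta_1$ we have $\Nm\fm\le X^{2/3-\epsilon}$ for some fixed $\epsilon>0$. The value $\varrho(\vartheta(\fk))$ is determined by $\fm$ up to $O(1/\log X)$. So that sum is $o(\mathcal M)$ by Lemma \ref{typeI}.
\end{proof}

We finish with Harman's sieve, arranged as in Heath-Brown's work on $x^3+2y^3$ \cite{HB}. Order the prime ideals by norm, breaking ties arbitrarily. Let $S(\fd,v)$ be the indicator that $\fd\mid\fn$ and that $\fn/\fd$ has no prime factor below $v$. On the supports of $a$ and $a'$,
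\[
\one_{\fn\text{ prime}}=S(1,X^\tau)-\sum_{X^\tau\le\Nm\fp\le\sqrt{\Nm\fn}}S(\fp,\fp).
\]
By Lemma \ref{typeI} and the upper bound sieve, the terms with $1/3-2\tau\le\vartheta(\fp)\le1/3+\tau$ have mass $O(\tau\mathcal M)$. To the terms with smaller $\fp$, apply Buchstab's identity
\[
S(\fd,\fp)=S(\fd,X^\tau)-\sum_{X^\tau\le\Nm\fp',\ \fp'<\fp}S(\fd\fp',\fp')
\]
repeatedly, for as long as $\vartheta(\fd)\le1/3+\tau$. Two kinds of terms remain.

The first kind is $S(\fd,X^\tau)$, where $\vartheta(\fd)\le1/3+\tau$ and the prime factors of $\fd$ have norm at least $X^\tau$. For these $\fd$ we have $\sum1/\Nm\fd\ll1/\tau$. Use Lemma \ref{typeI} and the fundamental lemma with level $X^{1/4}$. The total against $a-a'$ is $O(\tau^{-2}e^{-1/(4\tau)}\mathcal M)=O(\tau\mathcal M)$.

The second kind is $S(\fd,\fp)$ with $1/3+\tau<\vartheta(\fd)\le2/3-\tau$. This includes the original terms with $\vartheta(\fp)>1/3+\tau$. Here $\fn$ is a product of $O(1/\tau)$ primes, whose exponents $\vartheta$ are restricted by linear inequalities. Those $\fn$ having a divisor with $|\vartheta-1/2|\le\epsilon$ have mass $O_\tau(\epsilon)\mathcal M$, by Lemma \ref{typeI} and the upper bound sieve. For the rest, either $\fd$ or $\fn/\fd$ has exponent in $[1/3+\tau/2,1/2-\epsilon]$. Approximate the indicator of each region from above and below by continuous functions, and apply Lemma \ref{typeII}. The $a'$-mass near the boundaries is arbitrarily small, by the prime ideal theorem. Letting $\epsilon\to0$, we see that these terms contribute $o(\mathcal M)$.

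Since $\tau$ is arbitrary, we have proved that
\[
\sum_\fp a(\fp)\sim\mathcal M=X^{1/2+o(1)}.
\]
A prime ideal counted here has prime norm $|b^2-dy^2|=X^{1+o(1)}$, since the prime factors of $b$ are at most $X^{o(1)}$. It has $O(1)$ generators in the relevant region, so $a(\fp)\le X^{-1/6+o(1)}$. Hence at least $X^{2/3-o(1)}$ distinct primes occur. Replacing $X$ by $X^{1-\epsilon}$, for arbitrarily small $\epsilon$, gives Theorem \ref{main}.

\section{Class Numbers and Examples}

We return to the family \eqref{family}. Suppose that its discriminant is $\pm p$ with $p$ prime. If $P_{y,z}$ has an integer root $r$, its derivative there is $3r^2-z^2$, and the square of this divides $p$. So $3r^2-z^2=\pm1$. This Pell equation accounts for $O(\log X)$ primes $p\le X$.

In all other cases $P_{y,z}$ defines a cubic field of discriminant $\pm p$. Its Galois closure has group $S_3$, and inertia at $p$ is generated by a transposition. The closure is therefore an unramified cyclic cubic extension of $\Q(\sqrt{\pm p})$.

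When the sign is positive, $p\equiv1\pmod4$ and $\Q(\sqrt p)\subset\Q(\zeta_p)^+$. This extension is totally ramified at $p$, so the class number of $\Q(\sqrt p)$ divides $h_p^+$. Theorem \ref{main} now gives the following.

\begin{theorem}\label{class}
As $X\to\infty$, there are at least $X^{2/3-o(1)}$ primes $p\le X$ of each of the following two kinds.
\begin{enumerate}
\item There is a totally real cubic field of discriminant $p$, and $3$ divides both the class number of $\Q(\sqrt p)$ and $h_p^+$.
\item There is a cubic field of discriminant $-p$, and $3$ divides the class number of $\Q(\sqrt{-p})$.
\end{enumerate}
In particular, $h_p^+>1$ for infinitely many primes $p$.
\end{theorem}

The smallest members of the family already show each behavior.
\begin{center}
\begin{tabular}{c|c|r|c}
$(y,z)$&$P_{y,z}$&discriminant&quadratic class number\\\hline
$(1,1)$&$x^3-x+1$&$-23$&$3$\\
$(3,1)$&$x^3-x+3$&$-239$&$15$\\
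$(1,2)$&$x^3-4x+1$&$229$&$3$\\
$(3,2)$&$(x-1)(x^2+x-3)$&$13$&$1$
\end{tabular}
\end{center}
The last line is one of the Pell exceptions.

The proof uses only those $z$ with many small prime factors, so it does not give the expected asymptotic formula for all primes $y^2+z^6$. The factor of $h_p^+$ that it finds comes from the quadratic subfield. I do not know whether infinitely many cyclic cubic fields of prime conductor have class number greater than one.

\end{document}
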